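\documentclass[10pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}

\title{On distinct triangles in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $n$ points in $\R^3$, not all on a line, determine $\Omega(n^{2-\varepsilon})$ pairwise non-congruent triangles, for every $\varepsilon>0$. The exponent is optimal. It implies the exponent $2/3$ in the Erd\H os distinct distance problem in $\R^3$, as well as the optimal exponent for congruence classes of $k$-point subsets, for every $k\geq 3$. We represent pairs of congruent triangles by pairs of meeting lines and show that these lines are tangent to a polynomial vector field of low degree. Multiple concurrencies are controlled by an essentially sharp bound on the number of isometries that map many points of one set into another.
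\end{abstract}
\maketitle

\section{Introduction}
The distinct distance problem of Erd\H os \cite{E} asks how few distances $n$ points can determine. In the plane, Guth and Katz \cite{GK} proved the lower bound $\Omega(n/\log n)$. In $\R^3$ the cubic grid has $O(n^{2/3})$ distances, while for years the best known exponent was $3/5$, which follows from \cite{GK} and the recursion of Solymosi and Vu \cite{SV}. The exponent $2/3$ was reached in 2026 by Tidor, Yu and Zakharov \cite{TYZ}, and a preprint of OpenAI \cite{OAI} gives $\Omega(n^{2/d})$ in every dimension $d\geq3$.

A distance is a congruence class of two-point subsets. The next question concerns three-point subsets, see \cite{BMP} for this family of problems. Let $T(P)$ be the number of congruence classes of non-degenerate triangles with vertices in $P$. Both the regular $n$-gon and the cubic grid have $T(P)=O(n^2)$, and in the plane this order is known to be the minimum. A set with $t$ distances has $T(P)\leq t^3$, so a matching lower bound in $\R^3$ would contain the distance exponent $2/3$. In the other direction, adding a third vertex to one segment of each of $n^{2/3}$ lengths produces at most $n^{5/3}$ triangles, and we know of no published exponent above $5/3$. In this note we establish the exponent $2$. No result of \cite{TYZ} or \cite{OAI} is used.

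\medskip
We write $A\ll B$, $B\gg A$ or $A=O(B)$ if $A\leq CB$ for a constant $C$, which may depend on the small parameters $\varepsilon,\delta$ when these are present. The number $n$ is large in terms of these parameters, and $\lambda:=\log n$. A \emph{motion} is an orientation-preserving isometry of $\R^3$. We identify an isometry with its graph in $\R^3\times\R^3$. Two distinct motions have at most a line in common.

The planar result is due to Rudnev \cite{Ru12}.\footnote{When half of the points are collinear, one simply joins pairs of them to a point off their line.}

\begin{theorem}\label{th:plane}
A non-collinear set $P$ of $n$ points in $\R^2$ has $T(P)\gg n^2$.
\end{theorem}

Our approach shares its Klein quadric viewpoint with Rudnev's work \cite{Ru20} on line complexes, which builds on that of Zahl \cite{Za}. There a distance condition is expressed as the meeting of two lines, via the Klein quadric. Reguli are excluded by linear algebra, and the main obstacle is the concurrency of many lines. Rudnev treats it by counting pairs of line pencils with a common line, since such a pair forces a point to lie in a plane. We too count meeting lines, with a separate Klein quadric for each pair of points.

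View $\R^3$ as the imaginary quaternions. A motion has the form $p\mapsto(ap+b)a^{-1}$, where $a\neq 0$ and $ba^{-1}$ is imaginary, so it is a point $(a:b)$ of the real projective space $\P^7$. For $x=(p,p')\in\R^3\times\R^3$, the motions taking $p$ to $p'$ form the three-dimensional projective space
$$
F_x=\{(a:b):\ b=p'a-ap\}.
$$
This is a version of the Elekes--Sharir framework \cite{ES}, cf.\ \cite{BS}. In the chart $a=1+z$, $z\in\R^3$, with $v$ the imaginary part of $b$, the space $F_x$ becomes the affine subspace
\begin{equation}\label{flat}
v=(p'-p)+(p+p')\times z
\end{equation}
of $\R^6$.

Let $y=(q,q')\neq x$, and put $u=q-p$, $u'=q'-p'$. Then $F_x\cap F_y$ is empty unless $|u|=|u'|$. In that case it is a line $\ell_x(y)\subset F_x$ with Pl\"ucker vector $[u+u':u'-u]$. Thus, as in \cite{RS}, the Klein quadric of $F_x$ is
$$
\mathcal K=\{[u:u']:\ |u|^2=|u'|^2\}\subset \P^5,
$$
and two lines $[u_1:u_1']$, $[u_2:u_2']$ meet iff $u_1\cdot u_2=u_1'\cdot u_2'$. For $w=(r,r')$ this says that
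\begin{equation}\label{meet}
\ell_x(y)\mbox{ meets }\ell_x(w)\quad\Longleftrightarrow\quad (p,q,r)\mbox{ is congruent to }(p',q',r').
\end{equation}
The two lines coincide iff $x,y,w$ are collinear in $\R^6$. The planes inside $\mathcal K$ are the graphs of orthogonal maps. Hence a family of lines $\ell_x(y)$ is concurrent iff $x$ and all the $y$ lie in one motion, and coplanar iff they lie in one orientation-reversing isometry.

We need two incidence theorems. The first is due to Szemer\'edi and Trotter \cite{ST}. By generic projection it holds in a real affine or projective space of any dimension.

\begin{theorem}\label{th:ST}
There are $O(m^{2/3}l^{2/3}+m+l)$ incidences between $m$ points and $l$ lines. In particular, for $k\geq2$, there are $O(m^2/k^3+m/k)$ lines containing at least $k$ of the points.
\end{theorem}

Dyadic summation gives the following form of Beck's theorem. If no line contains more than $\eta|S|$ points of $S$, then for two independent uniform points of $S$,
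\begin{equation}\label{beck}
\Pr(\mbox{they coincide, or their line has more than $j$ points of }S)\ll j^{-1}+\eta .
\end{equation}
The second theorem is due to Guth and Katz \cite{GK}, see also \cite{Gu}.

\begin{theorem}\label{th:GK}
Let $L$ be a set of lines in $\R^3$, at most $B$ in any plane. For $k\geq3$, the number of points lying on at least $k$ lines is
$$
O\big(|L|^{3/2}k^{-2}+|L|Bk^{-3}+|L|k^{-1}\big).
$$
The same holds for $k=2$ if, in addition, at most $B$ lines lie on any doubly-ruled quadric.
\end{theorem}

Here is the count behind the proof. Suppose that $P$ has $t$ equally popular distances, so that there are about $n^4/t$ lines $\ell_x(y)$ in all. We show that, up to an error of about $n^4$ pairs, each line meets about $n^{2/3}$ others. By \eqref{meet}, there are then at most about $n^{14/3}/t+n^4$ pairs of congruent triangles. By Cauchy--Schwarz there are at least $n^6/t^3$. This forces $t$ to be at least about $n^{2/3}$, and so the number of pairs is at most about $n^4$.

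\medskip
Two estimates make this rigorous. For a set of lines $L$, let $R_D(L)$ be the sum of $k^2$ over all points and planes incident to $k\geq D$ lines of $L$. Call two lines a \emph{$D$-regulus pair} if they belong to opposite rulings of a doubly-ruled quadric, each ruling of which has at least $D$ lines of $L$. A line is \emph{tangent} to a vector field if, at each of its points, the field is zero or parallel to the line.

\begin{theorem}\label{t:field}
Let $D\geq2$, and let $L$ be a finite set of lines in $\R^3$, tangent to a nonzero polynomial vector field of degree at most $D$. The number of meeting pairs of lines in $L$, other than $D$-regulus pairs, is
$$
O\big((D^3+D|L|+R_D(L))\log^3(2+|L|)\big).
$$
\end{theorem}

The term $R_D$ is controlled by the next bound.

\begin{theorem}\label{t:rich}
Let $P,P'\subset\R^3$ have at most $n$ points each, and let $k\geq n^{2/3+4\delta}$, where $\delta>0$. Suppose that no line contains more than $k/2$ points of $P$. Then $O(n^{4+9\delta}/k^3)$ isometries map at least $k$ points of $P$ into $P'$.
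\end{theorem}

Together they give our main result.

\begin{theorem}\label{t:main}
For every $\varepsilon>0$, a non-collinear set $P$ of $n$ points in $\R^3$ has $T(P)\gg n^{2-\varepsilon}$.
\end{theorem}

\begin{corollary}\label{c:k}
For fixed $k\geq3$ and $\varepsilon>0$, such a set has $\Omega_{k,\varepsilon}(n^{k-1-\varepsilon})$ pairwise non-congruent $k$-point subsets.
\end{corollary}

\begin{remark}
The regular $n$-gon shows that the exponents $2$ and $k-1$ cannot be increased. We expect that $T(P)\gg n^2$, but do not prove it. Accordingly, Theorem \ref{t:main} recovers the distance exponent of \cite{TYZ}, but not the $\varepsilon$-free bound of \cite{OAI}.
\end{remark}

\section{Proofs}

We begin with the reguli. A pair of complementary real reguli consists of the null vectors in $V$ and in $V^\perp$, where $V\subset\R^3\times\R^3$ is a three-dimensional subspace on which the form $|u|^2-|u'|^2$ is non-degenerate and indefinite.

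Project the null vectors of $V$ to the two factors, and let $C,C'$ be the Zariski closures of the images. Define $E,E'$ in the same way from $V^\perp$. Each of these sets is a line, a plane or a non-degenerate quadric cone, according as the projection has rank $1$, $2$ or $3$. In the last two cases, each direction comes from at most two lines of the regulus.

For a cone whose quadratic form has eigenvalues $e_1,e_2$ of one sign and $e_3$ of the other, put $\alpha=e_1e_2/e_3^2>0$. For a plane put $\alpha=0$, and call its normal line its axis. The last case of the next lemma is a form of Ivory's classical theorem on confocal cones.

\begin{lemma}\label{l:reg}
One of the following holds.
\begin{enumerate}
\item[(a)] One of $C,E$ is a line, and the other is a plane or a circular cone with this line as its axis.
\item[(b)] $C$ and $E$ are perpendicular planes.
\item[(c)] None of $C,C',E,E'$ is a line, and $\alpha(C)-\alpha(E)$, $\alpha(C')-\alpha(E')$ are nonzero and of opposite signs.
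\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho,\rho'$ be the ranks of the two projections of $V$, so $\rho+\rho'\geq3$. A vector $(e,0)$ lies in $V^\perp$ iff $e$ is orthogonal to the first projection of $V$, and similarly for $(0,e)$. Hence the projections of $V^\perp$ have ranks $\rho',\rho$, in this order.

If $\rho=1$, then $V$ is spanned by $0\times W$, where $\dim W=2$, and a vector $(e,f)$ with $f\perp W$. A null vector $(u,u')\in V^\perp$ has $u'\perp W$, so $|u\cdot e|=|u'\cdot f|=|f||u|$. This is (a). The case $\rho'=1$ follows by exchanging $V$ and $V^\perp$.

If $\rho=\rho'=2$ and $e$ is normal to $C$, then $(e,0)\in V^\perp$. So $e\in E$, which is (b). If $\{\rho,\rho'\}=\{2,3\}$, then one of $C,E$ is a plane and the other a cone, and the roles are reversed for $C',E'$. This gives (c).

Finally, let $V=\{(u,Au)\}$ with $A$ invertible, so that $V^\perp=\{(A^Tu',u')\}$. The eigenvalues $s_i$ of $A^TA$ can be ordered so that $s_1,s_2$ lie strictly on one side of $1$ and $s_3$ on the other. The forms defining $C$ and $E'$ have eigenvalues $s_i-1$, while those defining $C'$ and $E$ have eigenvalues $1-1/s_i$. Therefore
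$$
\alpha(C)/\alpha(E)=\alpha(E')/\alpha(C')=s_1s_2/s_3^2\neq1,
$$
and (c) holds.
\end{proof}

Next we remove the hypotheses from Theorem \ref{th:GK}.

\begin{lemma}\label{l:GK}
Let $D\geq2$. Any finite set $L$ of lines in $\R^3$ has a family of disjoint subsets, each lying on a doubly-ruled quadric and having at least $D$ lines in both rulings, such that all but
$$
O\big((|L|^{3/2}+D|L|+R_D(L))\log^3(2+|L|)\big)
$$
meeting pairs lie within one of these subsets.
\end{lemma}

\begin{proof}
We may increase $D$, so assume $D\geq|L|^{1/2}$. Write $R=R_D(L)$ and $h=\log(2+|L|)$. Points on at least $D$ lines account for at most $R$ pairs, and we ignore them.

While a doubly-ruled quadric contains at least $D$ remaining lines, remove those lines as one subset. There are at most $D$ steps. A line not on a quadric meets at most four of its lines, so $O(D|L|)$ pairs have a line in a removed subset and the other line outside that subset. Subsets with fewer than $D$ lines in one ruling contain $O(D|L|)$ meeting pairs in total. The other subsets form the required family.

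Now, while some plane contains at least $D$ remaining lines, remove the lines of a richest plane. Again there are at most $D$ steps. For $B=D,2D,4D,\ldots$, collect into one class $L_B$ the lines removed in portions of size in $[B,2B)$. Then $B|L_B|\leq R$, and no plane contains $2B$ lines of $L_B$. The leftover lines form one more class, with fewer than $D$ lines in any plane.

Multiply the bound of Theorem \ref{th:GK} by $k^2$ and sum over dyadic $k\leq D$. This shows that each class contains $O(h|L|^{3/2}+R+D|L|)$ meeting pairs. Lines of different classes meet only where a line crosses an earlier removed plane, hence in at most $D|L|$ points. At such a point, if the classes have $c_1,c_2,\ldots$ lines, then
$$
\Big(\sum c_i\Big)^2\ll h^2+h\sum c_i(c_i-1),
$$
as there are $O(h)$ classes. Summing over the points proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:field}]
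Let $\nu$ be the vector field and $R=R_D(L)$. We first find a surface $\Sigma$ of degree at most $3D$, possibly empty, and at most two \emph{focal points} on each line of $L$ not contained in $\Sigma$, with the following property: if two lines not contained in $\Sigma$ meet, their common point is focal for at least one of them.

The polynomial field $\nu\times\partial_\nu\nu$ vanishes on every line of $L$. If it is not identically zero, let $\Sigma$ be the zero set of one of its nonzero coordinates. Then $\Sigma$ contains all the lines.

Otherwise the integral curves of $\nu$ are straight. Since $\nu$ is polynomial, the whole line $z+\R\nu(z)$ is tangent to $\nu$ whenever $\nu(z)\neq0$. Let $\Sigma$ be the zero set of a nonzero coordinate of $\nu$. For $\ell\not\subset\Sigma$, choose $z_0\in\ell$ with $\nu(z_0)\neq0$ and a plane $\Pi$ through $z_0$ transverse to $\ell$. Consider the map
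$$
\Pi\times\R\to\R^3,\qquad (z,\theta)\mapsto z+\theta\nu(z).
$$
Its Jacobian at $(z_0,\theta)$ is a polynomial in $\theta$ of degree at most two, nonzero at $\theta=0$. Its zeros define the focal points of $\ell$. Suppose that distinct lines $\ell,\ell'$ meet at a point which is focal for neither. By the inverse function theorem, every nearby point lies on two distinct lines tangent to $\nu$, one close to $\ell$ and one close to $\ell'$. Then $\nu$ vanishes on an open set, a contradiction.

We use the following classical facts about an irreducible complex surface of degree $e$, see \cite{GK}, \cite{Ko}. If it is not ruled, it contains at most $11e^2$ lines. If it is ruled and not a plane, its generators form an irreducible curve of degree $e$ in the Klein quadric (two conics for a smooth quadric), and it contains at most two other lines.

Split $L$ into three parts: the set $L_0$ of lines not contained in $\Sigma$, the set $L_1$ of generators of non-planar ruled components of $\Sigma$, and the remaining set $L_2$. Components of degrees $e,e'$ share at most $ee'$ lines. Hence the numbers of lines of $L$ on the individual components add up to at most $|L|+O(D^2)$.

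\emph{Pairs with a line in $L_1$.} Let $\Gamma$ be one of the curves of generators. Their degrees add up to $O(D)$. A line meets either all the lines of $\Gamma$ or at most $\deg\Gamma$ of them. The latter possibility accounts for $O(D|L|)$ pairs in all.

Consider then the lines meeting all of $\Gamma$. They lie in the orthogonal complement of the span of $\Gamma$ in $\P^5$. If $\Gamma$ does not lie in a plane, this complement is at most a line. It cannot be a line inside the Klein quadric, since the lines meeting a whole pencil form two planes in that quadric. So at most two lines meet all of $\Gamma$, and such curves contribute $O(D|L|)$ pairs in total.

If $\Gamma$ lies in a plane, there are two cases. Either the component is a cone, and the lines meeting all generators pass through its vertex. Or $\Gamma$ is a regulus, and these lines form the complementary regulus. In both cases the pairs are counted by $R$, or are $D$-regulus pairs, or number at most $D$ times the number of lines on the component. The total, without $D$-regulus pairs, is $O(R+D|L|+D^3)$.

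\emph{Pairs within $L_2$.} All but $O(D^2)$ lines of $L_2$ lie in planar components containing at least $D$ lines each. There are at most $3D$ such planes, so Cauchy--Schwarz gives $|L_2|\ll D^2+(DR)^{1/2}$. Hence $|L_2|^{3/2}\ll D^3+R$, and Lemma \ref{l:GK} gives the required bound.

\emph{The remaining pairs.} We may ignore points on at least $D$ lines. Pairs meeting at a focal point of one of their lines then number at most $2D|L|$. What is left are pairs $\ell\in L_0$, $\ell'\in L_2$ meeting at a point $z$ which is not focal for $\ell$. The point $z$ determines $\ell$, and there are at most $3D|L|$ such points, as they lie on $\Sigma$. Suppose $b$ lines of $L_2$ pass through $z$. Each subset from Lemma \ref{l:GK} contains at most two of them, so that lemma counts at least $b-2$ pairs at $z$. Summing $b=2+(b-2)$ over $z$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rich}]
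Write $k=n/K$, where we may assume $K\geq1$. We want to show that a point of $P\times P'$ lies, on average, in at most about $K^2$ of the isometries. When $K$ is close to $n^{1/3}$ this follows from the first lemma below. The second lemma reduces the general case to that one. Both are proved afterwards.

\begin{lemma}\label{l:path}
Let $X=A\times A'\subset\R^3\times\R^3$, where $|A|,|A'|\leq m\leq n$, and let $\kappa\geq n^\delta m^{2/3}$. Let $G$ be a set of motions. Suppose each $g\in G$ contains at least $\kappa$ points of $X$, and no line in $g$ contains more than $n^{-\delta}\kappa$ of them. Then
$$
\sum_{g\in G}|g\cap X|\ll\lambda^{23}\kappa|X|.
$$
\end{lemma}

\begin{lemma}\label{l:tree}
There is a constant $C_\delta$ such that, for $6\leq m_0<n$, there is a rooted tree of depth $O(\lambda)$ whose vertices are boxes $b=A\times A'\subseteq P\times P'$, each with a scale $m_b\geq|A|,|A'|$, and which has the following properties.

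The root is $P\times P'$. Each box other than a leaf is partitioned by its children, of which there are at most $C_\delta$. All scales lie in $[m_0/C_\delta,n]$, and the leaves have scale at most $m_0$. Finally, for every isometry $g$,
\begin{equation}\label{cross}
\sum_{b:\ b\cap g\neq\emptyset}m_b\ll n^{1+\delta}.
\end{equation}
\end{lemma}

By reflecting $P'$, it suffices to count motions. Apply Lemma \ref{l:tree} with $m_0=K^3n^{10\delta}<n$. For each box put $l_b=m_b/(Kn^{3\delta})$. Since $m_b\geq K^3n^{9\delta}$, we have $l_b\geq m_b^{2/3}$.

Let $g$ be one of the motions. A line in $g$ is \emph{rich in} $b$ if it contains at least $l_b$ points of $b$. A point $x\in g\cap(P\times P')$ is \emph{captured} if, for some box $b\ni x$, a line of $g$ that is rich in $b$ misses $x$.

By Theorem \ref{th:ST}, each side of $b$ has $O(Kn^{3\delta})$ lines with at least $l_b$ points. At most two motions map a given line and a given point off it to another such pair. Each $x$ lies in $O(\lambda)$ boxes. So the number of pairs $(g,x)$ with $x$ captured is
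\begin{equation}\label{cap}
O(\lambda K^2n^{2+6\delta}).
\end{equation}

Fix $g$, and let $U$ be the set of its uncaptured points lying in leaves where $g$ has a rich line. We claim that $|U|\leq k/2+o(k)$. In each leaf $U$ is collinear. Move up the tree, deleting points so as to preserve this property. If fewer than $C_\delta l_b$ points survive in $b$, delete them. Otherwise some child has at least $l_b$ surviving points. Their line is rich in $b$, so it contains all the uncaptured points of $b$. By \eqref{cross}, $O(kn^{-2\delta})$ points are deleted. The points surviving at the root are collinear, which proves the claim.

By \eqref{cross} again, the leaves with $|g\cap b|<n^\delta l_b$ contain $O(kn^{-\delta})$ points of $g$. Hence at least $k/3$ points of $g$ are either captured, or lie in a leaf $b$ where $g$ satisfies the hypotheses of Lemma \ref{l:path} with $m=m_b$ and $\kappa=n^\delta l_b\leq K^2n^{8\delta}$. The leaves partition $P\times P'$, so there are $O(\lambda^{23}K^2n^{2+8\delta})$ pairs $(g,x)$ of the second kind. Adding \eqref{cap} and dividing by $k/3$ proves the theorem.
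\end{proof}

\begin{proof}[Proof of Lemma \ref{l:path}]
We count paths $h,x,g,y$, in which the motions $h,g$ share the point $x$, and $y\in g$. A second path from $h$ to $y$ forces a line into the plane spanned by $h$ and $\ell_x(y)$, much as a line shared by two pencils forces a point into a plane in \cite{Ru20}. We show that this is rare. The paths from $h$ then have about $\kappa^3$ endpoints, which is more than $X$ contains. First we must discard the points whose motions concentrate on a line of $F_x$.

Let $I=\sum_{g}|g\cap X|\geq\kappa|G|$. Split each set $g\cap X$ into \emph{blocks} of between $\kappa$ and $3\kappa$ points, each labelled by its motion. A \emph{flag} is a block together with one of its points. Perform the following deletions as long as possible.
\begin{enumerate}
\item Delete a block that has fewer than $\kappa/2$ points left.
\item Delete a point lying in fewer than $\kappa$ remaining blocks.
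\item Delete a point $x$ if some line in $F_x$ contains more than a proportion $\lambda^{-21}$ of the motions of its remaining blocks. Choose such a line, call it the \emph{axis} of $x$, and call the corresponding flags at $x$ \emph{axial}.
\end{enumerate}

We bound the number $I_0$ of axial flags. The \emph{weight} of an axis is the number of points having it as their axis. These points are collinear and lie in a motion of $G$, so the weight is at most $n^{-\delta}\kappa$. If the axes of $(p,p')$ and $(q,q')$ meet, then $p=q$ implies $p'=q'$. Thus pairwise meeting axes have total weight at most $m$.

For dyadic $s$, consider the axes of weight in $[s,2s)$. There are at most $|X|/s$ of them. After a generic projection from $\P^7$ to three dimensions, at most $m/s$ lie in any plane. A motion lying on between $j$ and $2j$ of them accounts for at most $4js$ axial flags on these axes, and $js\leq m$.

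The cases with $js\leq n^{-\delta/2}\kappa$ contribute $O(\lambda n^{-\delta/2}I)$ flags in all. In the other cases $j\geq n^{\delta/2}\geq3$, and Theorem \ref{th:GK} bounds the contribution of the dyadic pair $(s,j)$ by a constant times
$$
js\left(\frac{|X|^{3/2}}{s^{3/2}j^2}+\frac{|X|m}{s^2j^3}+\frac{|X|}{sj}\right)\ll\frac{|X|m}{\sqrt{js}}\leq\kappa|X|.
$$
So $I_0\ll\lambda n^{-\delta/2}I+\lambda^2\kappa|X|$. If everything gets deleted, then $I\leq I/2+\kappa|X|+\lambda^{21}I_0$, and the lemma follows.

Suppose instead that some flags remain, and consider only those. Choose a uniform flag $(x,S')$, then a uniform block $S\ni x$, then a uniform point $y\in S$. Let $h,g$ be the motions of $S',S$. Let $G_x\subset F_x$ be the set of motions of the blocks containing $x$, and put $\gamma=|G_x|\geq\kappa$. Given $x$, the motions $g,h$ are independent and uniform in $G_x$. Given $S$, the points $x,y$ are independent and uniform in $S$.

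Call $y'\in S\setminus\{x\}$ \emph{light} if the line $xy'$ contains at most $\lambda$ points of $S$. We claim that the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(i)] The point $y$ is light, $g\neq h$, and the line $gh$ contains at most $\lambda$ points of $G_x$.
\item[(ii)] The conditional probability of $y$ given $x$ is at most $\lambda^3/\kappa^2$.
\item[(iii)] The point $h$ and the line $\ell_x(y)$ span a plane $\pi\subset F_x$, which contains at most $\lambda^3$ distinct lines $\ell_x(y')$ with $y'\in S$ light.
\item[(iv)] At most $2\lambda^5$ points $x'\in S'\setminus\{x\}$ have $\ell_x(x')\subset\pi$.
\end{enumerate}
In checking each statement we ignore the outcomes where an earlier one fails. Statement (i) follows from \eqref{beck}, applied to $S$ and to $G_x$.

For (ii), fix $x$ and $S$. Any other block containing $x$ meets $S$ within a line through $x$, so it contains at most $\lambda$ light points. The expected number of other blocks containing $x$ and $y$ is therefore at most $2\lambda\gamma/\kappa$. By Markov's inequality, with probability $1-o(1)$, at most $2\lambda^2\gamma/\kappa$ blocks contain both points. Each contributes at most $2/(\gamma\kappa)$ to the conditional probability of $y$.

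For (iii), fix $x$ and $S$ again. The probability that $h\in\ell_x(y)$ is $O(\lambda/\kappa)$. The lines of $F_x$ through $g$ form a projective plane, whose lines are the planes of $F_x$ through $g$. In this projective plane colour red the $O(\kappa)$ points $\ell_x(y')$ with $y'$ light. Colour blue the at most $\gamma$ points $gh$ allowed by (i). Each red-blue pair is chosen with probability $O(\lambda^2/(\kappa\gamma))$.

By Theorem \ref{th:ST}, there are $l\ll\kappa^2/j^3+\kappa/j$ lines with between $j$ and $2j$ red points. As $\gamma\geq\kappa$, the number of red-blue pairs on them is
$$
\ll j\big(l^{2/3}\gamma^{2/3}+l+\gamma\big)\ll\kappa\gamma\big(j^{-1}+(j/\kappa)^{1/3}\big).
$$
Summing over dyadic $j$, we see that $\pi$ has between $\lambda^3$ and $\kappa/\lambda^9$ red points with probability $O(1/\lambda)$.

There are $O(\lambda^9)$ planes with more red points than this. Those containing fewer than $\gamma/\lambda^{10}$ points of $G_x$ contain $h$ with total probability $O(1/\lambda)$. On the other hand, only $O(\lambda^{10})$ planes in all of $F_x$ contain at least $\gamma/\lambda^{10}$ points of $G_x$. This follows by inclusion-exclusion, since two planes share at most $\gamma/\lambda^{21}$ such points. Each of these planes corresponds to an isometry, so it contains $\ell_x(y)$ for at most $m$ points $y\in X$. By (ii), given $x$, the line $\ell_x(y)$ lies in one of them with probability $O(\lambda^{13}m/\kappa^2)=o(1)$. This proves (iii).

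For (iv), first fix $x$ and $S'$. By (i), a given $x'$ has $\ell_x(x')=gh$ with probability at most $\lambda/\gamma$. So, with probability $1-o(1)$, there are at most $\lambda^2$ such points $x'$. Now fix $S$ as well. Every other line $\ell_x(x')$ lies in exactly one plane through $gh$. Hence $O(\kappa/\lambda^5)$ of these planes receive more than $\lambda^5$ points $x'$. A plane as in (iii) arises from at most $\lambda^4$ light points $y$. So $\pi$ is one of these planes with probability $O(1/\lambda)$, which proves (iv).

Call an outcome \emph{good} if (i)--(iv) hold, and fix $S'$ so that good outcomes have conditional probability at least $1/2$. Suppose a good outcome reaches $y$ through $x$, and another outcome reaches $y$ through $x'\neq x$. Then $x'\neq y$, as $h\notin\ell_x(y)$, and any two of $x,x',y$ lie in a common motion. By \eqref{meet}, the line $\ell_x(x')$ meets $\ell_x(y)$. It also contains $h$, so it lies in $\pi$.

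By (iv), there are $O(\lambda^5)$ choices of $x'$, each made with probability at most $2/\kappa$. By (ii), the good outcomes ending at $y$ have total probability $O(\lambda^8/\kappa^3)$. Summing over $y\in X$ gives
$$
1\ll\lambda^8m^2/\kappa^3\leq\lambda^8n^{-3\delta},
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tree}]
We overlay partitions of the two sides, as is done for rich planar transformations in \cite{STa}, and use polynomials of bounded degree, as in \cite{SoT}.

Let $V\subset\mathbb C^3$ be an irreducible variety of dimension $e\geq1$. We need two facts, in which the constants depend on $\deg V$. For a finite set $A\subset\R^3$ and $r\geq2$, there is a real polynomial $f$ of degree $O(r^{1/e})$, not vanishing on $V$, such that each component of $\R^3\setminus Z(f)$ contains at most $|A|/r$ points of $A$ \cite[Theorem 4.2]{FPSSZ}. For any real polynomial $f$ of degree at most $d$, where $d\geq1$, the set $(V\cap\R^3)\setminus Z(f)$ has $O(d^e)$ components \cite[Theorem A.2]{SoT}.

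Each box $A\times A'$ carries irreducible varieties $V\supset A$ and $V'\supset A'$, of dimensions $e,e'$. The root has scale $n$ and $V=V'=\mathbb C^3$. A box of scale $m\leq m_0$ is a leaf.

Let $m>m_0$, and by symmetry let $e\leq e'$. If $e=0$, then $|A|\leq1$. Split $A'$ into three parts of size at most $m/2$, and give the resulting children scale $m/2$. An isometry meets at most one of them.

If $e\geq1$, take polynomials $f,f'$ for the two sides, with the same $r$. The products of the cells give children of scale $m/r$, with the same varieties. The number of them met by an isometry $g$ is at most the number of components of $(V\cap\R^3)\setminus Z(f\cdot(f'\circ g))$, which is $O(r)$. Choose $r$ so large, in terms of $\delta$ and the degrees, that this number is at most $r^{1+\delta}/2$. The rest of the box consists of
$$
(A\cap Z(f))\times A'\qquad\mbox{and}\qquad(A\setminus Z(f))\times(A'\cap Z(f')).
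$$
Split these according to the irreducible components of $V\cap Z(f)$ and $V'\cap Z(f')$. This gives children of scale $m$ with a smaller value of $e+e'$.

The varieties change at most six times along a branch. Hence all degrees, all values of $r$ and the numbers of children are bounded in terms of $\delta$, and the depth is $O(\lambda)$.

Fix $g$, and give each box it meets the weight $m_b^{1+\delta}$. The children that keep the varieties have at most half the weight of their parent in total. The other children have at most $C_\delta$ times that weight. By induction on $e+e'$, the total weight below a box is at most a constant times its own. This gives \eqref{cross}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\delta>0$, small in terms of $\varepsilon$. We first dispose of rich planes and lines.

If a plane contains at least $n/\lambda^4$ points, apply Theorem \ref{th:plane} to them, after adding one more point of $P$ if they are collinear. So assume there is no such plane. For rich lines we use the next lemma, whose proof is a calculation given at the end.

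\begin{lemma}\label{l:lines}
Let $P$ contain at least $i$ points on each of $j\geq3$ distinct lines, where $i$ is large. If the lines are not all parallel, then $T(P)\gg i^3$. If they are parallel, not coplanar, and $i\geq 8j^2$, then $T(P)\gg i^2j^2$.
\end{lemma}

While some line contains at least $n^{2/3+\delta/2}$ remaining points, remove them. Suppose that at least half of $P$ is removed. By dyadic pigeonholing we find $j$ lines with at least $i\geq n^{2/3+\delta/2}$ points each, where $n/\lambda\ll ij\leq n$. By our assumption on planes, $j\geq3$ and these lines are not coplanar. Lemma \ref{l:lines} then gives $T(P)\gg n^2/\lambda^2$.

Otherwise pass to a random subset of $\lfloor n/\lambda^2\rfloor$ of the remaining points. Call a pair in this subset \emph{ordinary} if its line contains no third point of the subset. By \eqref{beck} with $j=\lambda$, the expected proportion of pairs that are not ordinary is $O(1/\lambda)$. Renaming a suitable subset $P$ and its size $n$, we may assume the following: all but $o(n^2)$ pairs are ordinary, every plane contains at most $n/\lambda$ points, and every line contains at most $n^{2/3+\delta}$ points.

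Put $D=n^{2/3+4\delta}$. Our next task is to label triples so as to rule out $D$-regulus pairs. Say that a plane through the origin, or a non-degenerate quadric cone with vertex there, is \emph{rich at} $p\in P$ if it contains $q-p$ for at least $D/2$ ordinary pairs $pq$. Two such surfaces share at most four directions. By inclusion-exclusion there are $O(n/D)$ of them, and $O(n^2/D^2)=o(n)$ of the vectors $q-p$ lie on more than one.

Call a triple \emph{good} if its sides are ordinary and, for each ordering $p,q,r$ of its vertices:
\begin{enumerate}
\item $q-p$ lies on at most one surface rich at $p$;
\item $q-p$ is not on the axis of a plane or circular cone that is rich at $p$ and contains $r-p$;
\item $q-p$ and $r-p$ do not lie in two perpendicular planes rich at $p$.
\end{enumerate}
Good triples are non-collinear, and all but $o(n^3)$ triples are good. Indeed, given (1), condition (2) excludes at most one $q$ for each $p,r$. For (3), fix $p$, and let $\omega_Cn$ be the number of ordinary pairs $pq$ for which the plane $C$ is the only rich surface containing $q-p$. Then $\omega_C\leq1/\lambda$ and $\sum\omega_C\leq1$. Two distinct planes through the origin have just one common perpendicular plane through it. So, by Cauchy--Schwarz,
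$$
\Big(\sum_{C\perp E}\omega_C\omega_E\Big)^2\leq\sum_C\omega_C\Big(\sum_{E\perp C}\omega_E\Big)^2\leq 2/\lambda .
$$

For a side $pq$ of a good triple, let $\alpha_p(q)$ be the value of $\alpha$ on the surface rich at $p$ that contains $q-p$, or $0$ if there is none. The \emph{signature} of a good ordered triple $(p,q,r)$ consists of the signs of
$$
\alpha_p(q)-\alpha_p(r),\qquad\alpha_q(r)-\alpha_q(p),\qquad\alpha_r(p)-\alpha_r(q).
$$
There are at most $27$ signatures.

Give a pair of points the colour $s\in\{0,1,2,\ldots\}$ if the number of ordered pairs at the same distance lies in $[n^{s\delta},n^{(s+1)\delta})$. There are at most $2/\delta+1$ colours. By Ramsey's theorem and averaging, a positive proportion of the triples, depending only on $\delta$, is monochromatic. Hence, for some $M=n^{s\delta}$, there is a set $\mathcal T$ of $\gg n^3$ good ordered triples with all sides of colour $s$. Their sides take at most $n^2/M$ lengths.

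Let $N$ be the number of ordered pairs of triples in $\mathcal T$ that are congruent and have the same signature. By Cauchy--Schwarz,
\begin{equation}\label{lower}
N\gg n^6/T(P)\qquad\mbox{and}\qquad N\gg n^6/(n^2/M)^3=M^3.
\end{equation}

To bound $N$ from above, regard the second triple as lying in a generically rotated copy $P'$ of $P$. Then no line $\ell_x(y)$ with $x,y\in P\times P'$, and no intersection point of two such lines, lies at infinity in the chart \eqref{flat}.

Since $\binom{d+6}{6}>n^2\binom{d+3}{3}$ for some $d\ll n^{2/3}$, there is a nonzero polynomial $f(z,v)$ of degree at most $D$ that vanishes on all the subspaces $F_x$. We differentiate it, as in the joints problem \cite{GK0}. Let $\mu(x)\geq1$ be the least order of a partial derivative of $f$ that does not vanish identically on $F_x$. Choose a derivative $f_x$ of order $\mu(x)-1$ whose gradient does not vanish identically on $F_x$. Then $f_x$ vanishes on every $F_y$ with $\mu(y)\geq\mu(x)$.

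For $x=(p,p')$, let $L_x$ be the set of lines $\ell_x(y)$, $y=(q,q')$, where $\mu(y)\geq\mu(x)$ and $pq$, $p'q'$ are ordinary pairs of equal length and of colour $s$. Distinct $y$ give distinct lines. Differentiating the identity $f_x=0$ along \eqref{flat} gives
$$
\nabla_zf_x=(p+p')\times\nabla_vf_x\ \mbox{ on }F_x,\qquad\nabla_zf_x=(q+q')\times\nabla_vf_x\ \mbox{ on }F_y.
$$
Let $\nu(z)$ be the restriction of $\nabla_vf_x$ to $F_x$. By the first identity, $\nu$ is not identically zero. Subtracting the identities shows that, on $\ell_x(y)$, it is a multiple of $(q+q')-(p+p')$, which is the direction of that line. Thus all lines of $L_x$ are tangent to $\nu$, and Theorem \ref{t:field} applies to $L_x$.

Take a pair of triples counted by $N$. Name its three pairs of corresponding vertices $x=(p,p')$, $y=(q,q')$, $w=(r,r')$, so that $\mu(x)$ is least. By \eqref{meet}, $\ell_x(y)$ and $\ell_x(w)$ are distinct meeting lines of $L_x$.

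They do not form a $D$-regulus pair. If they did, the sets $C,E,C',E'$ of Lemma \ref{l:reg} would contain $q-p$, $r-p$, $q'-p'$, $r'-p'$ respectively. Each of them that is not a line would be rich, at $p$ or at $p'$. Cases (a) and (b) would then contradict goodness, and case (c) would contradict the equality of signatures.

It remains to sum the bound of Theorem \ref{t:field} over $x$. By the choice of colour, $\sum_x|L_x|\leq n^{2+\delta}M$. A point or plane of $F_x$ incident to $k$ lines of $L_x$ is an isometry containing $x$ and at least $k$ points of $P\times P'$. Writing $k_g=|g\cap(P\times P')|$ and applying Theorem \ref{t:rich} dyadically, we get
$$
\sum_xR_D(L_x)\leq\sum_{g:\ k_g\geq D}k_g^3\ll\lambda n^{4+9\delta}.
$$
Therefore
$$
N\ll\lambda^3\big(n^2D^3+Dn^{2+\delta}M+\lambda n^{4+9\delta}\big)\ll n^{4+13\delta}+n^{8/3+6\delta}M.
$$
The second inequality in \eqref{lower} now gives $M\ll n^{4/3+5\delta}$. Hence $N\ll n^{4+13\delta}$, and the first inequality in \eqref{lower} gives $T(P)\gg n^{2-13\delta}$. Passing to the subset cost only a power of $\log n$, so the theorem follows.
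\end{proof}

\begin{proof}[Proof of Corollary \ref{c:k}]
Choose one ordered triangle from each congruence class, and extend it in all ways to a $k$-tuple of distinct points of $P$. An isometry fixing the three vertices is the identity or the reflection in their plane. So at most two of these $\gg T(P)n^{k-3}$ ordered tuples lie in any one congruence class. Forgetting the order loses a factor of at most $k!$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:lines}]
Keep exactly $i$ points on each line. Suppose first that three of the lines are not all parallel. Write their points as $p_a=o_a+t_ae_a$, $a=1,2,3$, with unit vectors $e_a$. Put $c_{ab}=e_a\cdot e_b$ and
$$
h_{ab}=(p_a-p_b)\cdot e_a=t_a-c_{ab}t_b+\mbox{const}.
$$
Up to sign, the map from $(t_1,t_2,t_3)$ to the three squared side lengths has Jacobian
$$
8(h_{12}h_{23}h_{31}+h_{21}h_{32}h_{13}).
$$
The coefficient of $t_1t_2t_3$ in this cubic is $16(1-c_{12}c_{23}c_{31})\neq0$. So all but $O(i^2)$ of the $i^3$ triples have nonzero Jacobian, and all but $O(i^2)$ are non-collinear. By B\'ezout's theorem, at most eight triples with nonzero Jacobian have the same ordered side lengths. Hence $T(P)\gg i^3$.

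Now let the lines be vertical. Their horizontal cross-section is a non-collinear set of $j$ points. By Theorem \ref{th:plane}, we can choose $J$ ordered triples of lines, where $j^2\ll J\leq j^2$, whose cross-sections are pairwise non-congruent non-degenerate triangles.

For each triple fix a vertex on the first line, and let $\xi,\eta$ be the heights of the other two vertices above it. The vector of squared side lengths is
$$
\sigma+\big(\xi^2,\eta^2,(\xi-\eta)^2\big),
$$
where $\sigma$ is the corresponding vector for the cross-section. As $(\xi,\eta)$ ranges over $\R^2$, these vectors are Zariski dense in a non-degenerate quadric cone with vertex $\sigma$. The $J$ cones have distinct vertices, so they are distinct.

The equation of any other cone therefore gives a nonzero polynomial in $\xi,\eta$ of degree at most four. It vanishes for at most $4i$ of the $i^2$ choices. So each triple of lines has at least $i^2-4iJ\geq i^2/2$ triangles whose vectors lie on no other cone, and at most four of these share a vector. It follows that $T(P)\gg Ji^2\gg i^2j^2$.
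\end{proof}

\end{document}
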